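\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools,enumitem,a4wide}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Ind}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\ot}{\mathbin{\overline\otimes}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\supp}{supp}

\title{Almost uniform ergodic theorems and property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
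We determine, for every countable group, the integrability required for an almost uniform ergodic theorem on tracial von Neumann algebras. For a group with property (T), the Ces\`aro means of a random walk converge almost uniformly on all of $L_1$. For every other group, no sequence of averages works for any distribution outside $L_2$. This applies in particular to all F\o lner sequences of infinite amenable groups.

The negative part comes from a criterion for arbitrary sequences of Markov maps. The positive part comes from a one-sided maximal inequality for sequences of bounded variation.
\end{abstract}

\maketitle

\section{Introduction}

By Egorov's theorem, almost everywhere convergence on a probability space means uniform convergence off sets of small measure. In a von Neumann algebra the small set becomes a projection, which can be removed on one side or on both. This gives two notions, \emph{almost uniform} (a.u.) convergence and the weaker \emph{bilateral} almost uniform convergence. Lance \cite{Lan76} proved that the ergodic averages of a bounded element converge a.u., and Yeadon \cite{Yea77} obtained bilateral convergence on $L_1$. Junge and Xu \cite{JX07} proved a.u.\ convergence on $L_p$ for $2<p<\infty$, and it also holds for $p=2$ \cite{Lit12}.

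The exponent $2$ reappears for group actions. For free groups \cite{AD06}, groups of polynomial growth \cite{HLW21} and amenable groups \cite{CW22}, the theorems below $L_2$ are bilateral. Whether this reflects a real obstruction was a long-standing question. Hong and Ricard \cite{HR} showed that it does: for each $1\le p<2$ they found a martingale, and ergodic averages of a single map, that do not converge a.u.\ in $L_p$.

A counterexample for given averages does not decide whether a group has an ergodic theorem, because other averages may behave better. In the commutative theory some F\o lner sequences fail \cite{AdJ75}, and yet every amenable group has one that works on $L_1$ \cite{Lin01}. This leaves the following problem.
\begin{quote}
\emph{Which groups admit averages that converge almost uniformly below $L_2$, and under what integrability assumption?}
\end{quote}
We have not seen it posed in this generality. This paper solves it for all countable groups and all averages.

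Let $\alpha$ be a trace-preserving action of a countable group $G$ on a von Neumann algebra $\M$ with a faithful normal tracial state $\tau$. Let $\Eb$ be the conditional expectation onto the fixed points. A sequence $(\nu_n)_{n\ge1}$ of probability measures on $G$ defines the averages
\[
A_n(x):=\sum_{g\in G}\nu_n(g)\,\alpha_g(x).
\]
We write $\R$ for the hyperfinite $\mathrm{II}_1$ factor.

\begin{thm}\label{thm:intro}
Let $G$ be a countable group.
\begin{enumerate}[label={\emph{(\arabic*)}}]
\item Suppose that $G$ has property \emph{(T)}. Let $\nu$ be a symmetric probability measure whose support is finite, generates $G$ and contains the identity. Put $\nu_n=\frac1n\sum_{j=0}^{n-1}\nu^{*j}$. Then, for every action and every $x\in L_1(\M)$,
\[
A_n(x)\to\Eb x\quad\text{almost uniformly.}
\]
\item Suppose that $G$ does not have property \emph{(T)}. Then there is an action on $\M=L_\infty([0,1])\ot\R$ with the following property. For every sequence $(\nu_n)$, and every distribution on $[0,\infty)$ with finite mean and infinite second moment, there is $x\in L_1(\M)$ such that $|x|$ has this distribution and $A_n(x)$ does not converge almost uniformly to $\Eb x$.
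\end{enumerate}
\end{thm}

If $\nu$ has full support, its Ces\`aro means converge a.u.\ on $L_2$ for every group, by \cite{Lit12}. The threshold is therefore $L_1$ for Kazhdan groups and exactly $L_2$ for all others. Compared with \cite{HR}, part (2) covers all averages and all distributions outside $L_2$, rather than particular averages and the spaces $L_p$. Part (1) shows that the obstruction can disappear altogether. For a single action, the dividing property is strong ergodicity (Theorem~\ref{thm:action}).

The proofs combine the following ingredients.
\begin{itemize}
\item Along widely separated times, averages can be made to imitate a martingale. Comparisons of this kind are familiar from \cite{JKRW98}. We use Ramsey's theorem to extract such a pattern from any sequence of Markov maps that converges pointwise but not uniformly. The resulting necessary condition plays a role similar to Bourgain's entropy criterion \cite{Bou88}.
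\item On this pattern we place an element of small support that is spread evenly over a partition of the identity. Matrix examples of this type underlie \cite{HR}. Ours has a prescribed distribution and detects the $L_2$-norm up to a constant.
\item A one-sided variant of Cuculescu's construction \cite{Cuc71} shows that sequences of bounded variation in $L_1$ converge a.u. A spectral gap supplies this variation bound once a projection of small trace has been removed.
\end{itemize}

Section~\ref{sec:prelim} states the two technical theorems and derives Theorem~\ref{thm:intro} and its variants from them. Section~\ref{sec:model} constructs the finite examples, and Section~\ref{sec:generic} turns them into divergent sequences. Section~\ref{sec:bv} proves the convergence theorem.

\section{Preliminaries and scheme of the proof}\label{sec:prelim}

\subsection{Noncommutative integration}

All von Neumann algebras carry a faithful normal tracial state, always denoted by $\tau$. We refer to \cite{PX03} for the spaces $L_p(\M)$. For projections we use the inequality $\tau(\bigvee_ke_k)\le\sum_k\tau(e_k)$.

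\begin{definition}
A sequence $(x_n)$ in $L_1(\M)$ converges \emph{almost uniformly} to $x$ if, for every $\e>0$, there is a projection $e\in\M$ with $\tau(1-e)\le\e$ and $\norm{(x_n-x)e}_\infty\to0$.
\end{definition}

This convergence is compatible with linear combinations and implies convergence in measure. It also implies that
\begin{equation}\label{eq:bounded}
\forall\e>0\ \ \exists e:\qquad \tau(1-e)\le\e\quad\text{and}\quad\sup_n\norm{x_ne}_\infty<\infty .
\end{equation}
To see this, intersect the projection in the definition with spectral projections of $|x|$ and of finitely many $|x_n|$.

A \emph{Markov map} is a normal, unital, completely positive, trace-preserving map $\Phi:\M\to\M$. It is a contraction on each $L_p(\M)$. We use the same letter for $\Phi\otimes\id$ on $\M\ot\N$ when no confusion can arise. For a linear map $\Delta$ on $\M$, set
\[
\norm{\Delta}_{\infty\to2}:=\sup\{\norm{\Delta x}_2:\ x\in\M,\ \norm x_\infty\le1\}.
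\]
We say that Markov maps $\Phi_n$ \emph{converge pointwise} to $P$ if $\norm{\Phi_nx-Px}_2\to0$ for every $x\in\M$. In that case $P$ is a Markov map, and by density $\Phi_nx\to Px$ in $L_1$ for every $x\in L_1(\M\ot\N)$.

\begin{lem}\label{lem:tensor}
Let $\Delta$ be a difference of two Markov maps on $\M$. For every $\N$,
\[
\norm{\Delta\otimes\id_\N}_{\infty\to2}\le4\norm\Delta_{\infty\to2}^{1/2}.
\]
\end{lem}

\begin{proof}
We may assume that $\theta:=\norm\Delta_{\infty\to2}>0$. By Kaplansky's density theorem it suffices to consider a contraction $x=\sum_ix_i\otimes r_i$, where the sum is finite and the $r_i$ are orthonormal in $L_2(\N)$. Applying $\id\otimes\tau$ to $x^*x$ and $xx^*$ gives $\sum x_i^*x_i\le1$ and $\sum x_ix_i^*\le1$.

Let $X=\sum\gamma_ix_i$, with independent standard complex Gaussian variables $\gamma_i$, and let $\mathbf E$ denote expectation in these variables. Then
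\[
\mathbf E\norm X_4^4=\tau\Big(\big(\textstyle\sum x_i^*x_i\big)^2\Big)+\tau\Big(\big(\textstyle\sum x_ix_i^*\big)^2\Big)\le2,
\qquad
\mathbf E\norm{\Delta X}_2^2=\norm{(\Delta\otimes\id)x}_2^2 .
\]
Splitting $X$ with the projection $\Ind_{[0,T]}(|X|)$ gives $\norm{\Delta X}_2\le\theta T+2\norm X_4^2/T$. Take $T=\theta^{-1/2}$ and use $1+2\sqrt2\le4$.
\end{proof}

\subsection{Strong ergodicity and property (T)}

For a probability measure $\nu$ on $G$, write $A_\nu=\sum_g\nu(g)\alpha_g$. For $z\in L_2(\M)$ we have
\begin{equation}\label{eq:dirichlet}
\sum_g\nu(g)\norm{\alpha_gz-z}_2^2=2\operatorname{Re}\langle z-A_\nu z,z\rangle .
\end{equation}
A sequence $(x_j)$ bounded in $\M$ is \emph{asymptotically invariant} if $\norm{\alpha_gx_j-x_j}_2\to0$ for all $g$. The action is \emph{strongly ergodic} if every such sequence satisfies $\norm{x_j-\tau(x_j)}_2\to0$.

\begin{lem}\label{lem:strong}
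An action is strongly ergodic if and only if $\inf_\nu\norm{A_\nu-\tau}_{\infty\to2}=0$. The infimum may be restricted to finitely supported measures.
\end{lem}

\begin{proof}
If $(x_j)$ is an asymptotically invariant sequence of contractions, then $\norm{A_\nu x_j-x_j}_2\to0$. Hence $\limsup_j\norm{x_j-\tau(x_j)}_2\le\norm{A_\nu-\tau}_{\infty\to2}$ for every $\nu$. This proves one implication.

Conversely, let $\nu$ have full support and put $C_m=\frac1m\sum_{j<m}A_\nu^j$. For any contractions $x_m$, the elements $y_m=C_mx_m$ satisfy $\norm{y_m-A_\nu y_m}_\infty\le2/m$. By \eqref{eq:dirichlet} they are asymptotically invariant, so strong ergodicity gives $\norm{C_mx_m-\tau(x_m)}_2\to0$. Thus $\norm{C_m-\tau}_{\infty\to2}\to0$. Finally, finitely supported probability measures are $\ell_1$-dense among all probability measures.
\end{proof}

We will use three classical facts.
\begin{enumerate}[label=(F\arabic*)]
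\item If $G$ has property (T) and $S$ is a finite generating set, there is $\kappa>0$ such that $\max_{g\in S}\norm{\pi(g)\xi-\xi}\ge\kappa\norm\xi$ for every unitary representation $\pi$ and every $\xi$ orthogonal to its invariant vectors \cite{BHV08}.
\item If $G$ does not have property (T), it has an ergodic measure-preserving action on $[0,1]$ that is not strongly ergodic \cite{CoW80}.
\item An ergodic measure-preserving action of an amenable group on $[0,1]$ is never strongly ergodic \cite{Sch81}.
\end{enumerate}

\subsection{Outline of the strategy and main results}

Our first technical result involves no group. We identify $\R$ with $1\otimes\R\subset\M\ot\R$. The unitary group of $\M\ot\R$ is a complete metric space for $\norm\cdot_2$.

\begin{mainthm}\label{thm:A}
Let $(\Phi_n)$ be Markov maps on $\M$ that converge pointwise to $P$, and assume that
\begin{equation}\label{eq:nonuniform}
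\limsup_{n\to\infty}\norm{\Phi_n-P}_{\infty\to2}>0 .
\end{equation}
There is $\gamma>0$ such that the following holds for every positive $y\in L_1(\R)\setminus L_2(\R)$. For all $w$ in a comeagre set of unitaries of $\M\ot\R$,
\[
\sup_n\norm{\Phi_n(yw)e}_\infty=\infty\qquad\text{for every projection $e$ with $\tau(1-e)\le\gamma$.}
\]
In particular, $\Phi_n(yw)$ does not converge almost uniformly.
\end{mainthm}

The second result gives convergence when each height of the function is averaged out soon after its translates cease to have small support.

\begin{mainthm}\label{thm:B}
Let $(A_n)$ be the averages of an action on $\M$ with respect to finitely supported measures $(\nu_n)$, and assume that they converge pointwise to $\Eb$. Suppose that there are a constant $C$ and positive numbers $H_k$ increasing to infinity such that, for every $k\ge1$,
\begin{enumerate}[label={\emph{(\roman*)}}]
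\item $|\supp\nu_1\cup\dots\cup\supp\nu_{k-1}|\le H_k$;
\item $\sum_{n\ge k}\norm{A_{n+1}z-A_nz}_1\le C(\norm z_1+2^{-k})$ whenever $\norm z_\infty\le H_{k+1}$.
\end{enumerate}
Then $A_n(x)\to\Eb x$ almost uniformly for every $x\in L_1(\M)$.
\end{mainthm}

Theorem~\ref{thm:A} is proved in Sections~\ref{sec:model} and~\ref{sec:generic}, and Theorem~\ref{thm:B} in Section~\ref{sec:bv}. Together they give a complete answer for a single action with operator coefficients.

\begin{thm}\label{thm:action}
Let $\alpha$ be an ergodic action of $G$ on $\M$, so that the expectation onto the fixed points of $\alpha\otimes\id$ is $\Eb=\tau\otimes\id$. The following are equivalent.
\begin{enumerate}[label={\emph{(\alph*)}}]
\item The action $\alpha$ is strongly ergodic.
\item There are finitely supported measures $(\nu_n)$ such that $A_n(x)\to\Eb x$ a.u.\ for every $\N$ and every $x\in L_1(\M\ot\N)$.
\item There are measures $(\nu_n)$ and a positive $y\in L_1(\R)\setminus L_2(\R)$ such that $A_n(yw)\to\Eb(yw)$ a.u.\ for every unitary $w\in\M\ot\R$.
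\end{enumerate}
\end{thm}

\begin{proof}
(a)$\Rightarrow$(b). Put $H_1=1$. Given $H_n$, Lemmas~\ref{lem:tensor} and~\ref{lem:strong} provide a finitely supported $\nu_n$ such that
\[
\norm{A_n-\Eb}_{\infty\to2}\le2^{-n}/H_n\quad\text{on $\M\ot\N$, for every $\N$.}
\]
Then set $H_{n+1}=\max(2H_n,|\supp\nu_1\cup\dots\cup\supp\nu_n|)$, so that condition (i) of Theorem~\ref{thm:B} holds. If $\norm z_\infty\le H_{k+1}$, then $\norm{A_nz-\Eb z}_1\le2^{-n}$ for $n>k$. Hence
\[
\sum_{n\ge k}\norm{A_{n+1}z-A_nz}_1\le2\norm z_1+2^{1-k},
\]
and Theorem~\ref{thm:B} applies.

The implication (b)$\Rightarrow$(c) is immediate.

(c)$\Rightarrow$(a). Take $w=u\otimes1$ with $u\in\M$ unitary. Then $(A_nu-\tau(u))\otimes y\to0$ in measure. The projection $q=\Ind_{[1,\infty)}(y)$ is nonzero. Multiplying by the bounded operator $y^{-1}q$, we see that the bounded sequence $(A_nu-\tau(u))\otimes q$ tends to $0$ in measure, and therefore in $L_2$. Since unitaries span $\M$, the maps $A_n$ converge pointwise to $\tau$. Theorem~\ref{thm:A} now forces $\norm{A_n-\tau}_{\infty\to2}\to0$, and Lemma~\ref{lem:strong} gives (a).
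\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
(1) Let $S=\supp\nu$, $s=|S|+1$ and $H_k=s^k$. Condition (i) of Theorem~\ref{thm:B} holds because $\supp\nu_n\subset S^{n-1}$.

The operator $A_\nu$ is self-adjoint on $L_2(\M)$ and is bounded below by $2\nu(1_G)-1>-1$. Together with (F1) and \eqref{eq:dirichlet}, this gives $\theta\in(0,1)$ such that
\[
\norm{A_\nu^jz-\Eb z}_2\le\theta^j\norm z_2,\qquad j\ge0 .
\]
In particular $A_n$ converges pointwise to $\Eb$. Fix an integer $L$ with $\theta^Ls\le1/2$.

Let $\norm z_\infty\le s^{k+1}$, and put $d_j=A_\nu^jz-\Eb z$. We bound $\norm{d_j}_1$ by $2\norm z_1$ for $j<Lk$, and by $\theta^js^{k+1}$ for $j\ge Lk$. This gives
\[
\Sigma:=\sum_{j\ge0}\norm{d_j}_1\le2Lk\norm z_1+\frac{s}{1-\theta}\,2^{-k}.
\]
Since
\[
A_{n+1}z-A_nz=\frac{d_n}{n+1}-\frac{d_0+\dots+d_{n-1}}{n(n+1)},
\]
we obtain $\sum_{n\ge k}\norm{A_{n+1}z-A_nz}_1\le2\Sigma/k$. This is condition (ii).

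(2) Take the action given by (F2), tensored with the trivial action on $\R$. Choose a positive $y\in L_1(\R)$ with the prescribed distribution. Condition (c) of Theorem~\ref{thm:action} fails, so for every $(\nu_n)$ there is a unitary $w$ such that $A_n(yw)$ does not converge a.u.\ to $\Eb(yw)$. The operator $|yw|=w^*yw$ has the same distribution as $y$.
\end{proof}

\subsection{Further remarks}

Cadilhac and Wang \cite{CW22} proved that every countable amenable group has a F\o lner sequence along which the averages of all actions converge a.u.\ on $L_2$. By (F3) and Theorem~\ref{thm:action}, neither a different sequence nor a finer integrability assumption can improve this, even for one fixed action.

\begin{cor}
Let an amenable group act ergodically on $[0,1]$, preserving the measure, and trivially on $\R$. For every F\o lner sequence and every positive $y\in L_1(\R)\setminus L_2(\R)$, there is $x\in L_1([0,1];L_1(\R))$ with $|x^*|=y$ whose averages do not converge almost uniformly to $\int x$.
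\end{cor}

Theorem~\ref{thm:A} also has a converse up to subsequences.

\begin{cor}
Let Markov maps $\Phi_n$ on $\M$ converge pointwise to $P$. If $\liminf_n\norm{\Phi_n-P}_{\infty\to2}=0$, then some subsequence converges a.u.\ on $L_p(\M\ot\N)$ for all $p>1$ and all $\N$. Otherwise, every subsequence fails to converge a.u.\ at some element of $L_1(\M\ot\R)$ whose modulus has any prescribed integrable distribution with infinite second moment.
\end{cor}

\begin{proof}
The second assertion is Theorem~\ref{thm:A}. For the first, choose $n_j$ with $\norm{\Phi_{n_j}-P}_{\infty\to2}\le16^{-j}$. Cutting $x$ at height $2^j$ and using Lemma~\ref{lem:tensor} gives
\[
\norm{\Phi_{n_j}x-Px}_1\le4\cdot2^{-j}+2\cdot2^{-j(p-1)}\norm x_p^p .
\]
This is summable in $j$, so Lemma~\ref{lem:bv} below applies.
\end{proof}

The second alternative occurs for the dyadic martingale on $[0,1]$, as one sees by testing on Rademacher functions. Testing on characters shows that it also occurs for the Fej\'er and Poisson means on the circle.

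\section{Finite examples}\label{sec:model}

Throughout this section and the next, $(\Phi_n)$ satisfies the assumptions of Theorem~\ref{thm:A}. We write $\Delta_n=\Phi_n-P$, so that $\norm{\Delta_nx}_\infty\le2\norm x_\infty$.

\subsection{Extraction of a martingale pattern}

For the ergodic averages of an amenable group, one can choose unitaries $v_1,\dots,v_N$ such that the $j$-th selected average nearly kills $v_1,\dots,v_{j-1}$ and nearly fixes the others. This is how a reverse martingale behaves. General Markov maps need not fix anything, but a similar pattern survives at the level of Gram matrices.

Given unitaries $v_1,\dots,v_N\in\M$ and a finite nonempty set $B\subset\mathbb N$, define a positive element $g^B$ of $M_N(\M)$ by
\[
g^B_{il}:=\frac1{|B|}\sum_{n\in B}(\Delta_nv_i)^*(\Delta_nv_l).
\]

\begin{lem}\label{lem:ramsey}
There is $\delta\in(0,1]$ with the following property. For every $N\ge1$ and $\e>0$, there are unitaries $v_1,\dots,v_N\in\M$, finite nonempty sets $B_1,\dots,B_N\subset\mathbb N$, sets $I_1,\dots,I_N\subset\{1,\dots,N\}$ and a positive $g\in M_N(\M)$ such that:
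\begin{enumerate}[label={\emph{(\arabic*)}}]
\item either $I_j=\{j\}$ for all $j$, or $I_j=\{j,\dots,N\}$ for all $j$;
\item $g_{jj}\le4$ and $\tau(g_{jj})\ge\delta^2$ for all $j$;
\item $\norm{g^{B_j}_{il}-\Ind_{\{i,l\in I_j\}}\,g_{il}}_2\le\e$ for all $i,j,l$.
\end{enumerate}
\end{lem}

\begin{proof}
Every contraction is a linear combination of four unitaries with coefficients of modulus at most $1/2$. By \eqref{eq:nonuniform}, there are therefore $\delta_0>0$, integers $n_1<n_2<\cdots$ and unitaries $u_k$ such that the elements
\[
c_{kj}:=\Delta_{n_k}u_j
\]
satisfy $\norm{c_{kk}}_2\ge\delta_0$. Pointwise convergence gives $\norm{c_{kj}}_2\to0$ as $k\to\infty$, for each $j$. After a diagonal extraction we may assume that the limits
\[
\theta_k=\lim_{j\to\infty}\norm{c_{kj}}_2,\qquad\theta=\lim_{k\to\infty}\theta_k
\]
exist. These choices do not depend on $N$ or $\e$.

\medskip
\noindent\textit{The case $\theta=0$.} Put $\delta=\min(\delta_0,1)$. Choose $k_1<\dots<k_N$ successively so that $\theta_{k_j}<\e/2$ and
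\[
\norm{c_{k_ik_j}}_2\le\e/2\qquad(i\ne j).
\]
At step $j$, any sufficiently large $k_j$ will do. Take $v_j=u_{k_j}$, $B_j=\{n_{k_j}\}$ and $I_j=\{j\}$, and let $g$ be diagonal with $g_{jj}=|c_{k_jk_j}|^2$. The three properties follow from $\norm{c_{kj}}_\infty\le2$.

\medskip
\noindent\textit{The case $\theta>0$.} Put $\delta=\min(\theta/2,1)$. Passing to a subsequence, we may assume that
\begin{equation}\label{eq:triangular}
\norm{c_{kj}}_2\ge\theta/2\quad(k<j),\qquad\norm{c_{kj}}_2\le\e/2\quad(k>j).
\end{equation}
Set $\zeta_k^{il}=c_{ki}^*c_{kl}$, so that $\norm{\zeta_k^{il}}_2\le4$. Divide $[-16,16]$ into finitely many intervals of length at most $\e^2/8$. By Ramsey's theorem, after two more extractions, the numbers
\[
\operatorname{Re}\langle\zeta_k^{il},\zeta_{k'}^{il}\rangle
\]
lie in one of these intervals for all $k<k'<i<l$, and in one of them for all $k<k'<i=l$.

Let $K$ and $K'$ be disjoint sets of cardinality $m\ge128/\e^2$, both lying below $i\le l$. Put $s_k=1$ on $K$ and $s_k=-1$ on $K'$, and let $\beta$ be a point of the relevant interval. Since $\sum s_k=0$,
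\begin{equation}\label{eq:blocks}
\Big\|\frac1m\sum_{k\in K\cup K'}s_k\zeta_k^{il}\Big\|_2^2
=\frac1{m^2}\sum_{k,k'}s_ks_{k'}\big(\operatorname{Re}\langle\zeta_k^{il},\zeta_{k'}^{il}\rangle-\beta\big)
\le\frac{\e^2}2+\frac{64}m\le\e^2 .
\end{equation}
Taking adjoints gives the same bound when $i>l$.

Now choose sets $K_j$ of cardinality $m$ and indices $k_j$ in the order
\[
K_1<k_1<K_2<k_2<\dots<K_N<k_N .
\]
Take $v_j=u_{k_j}$, $B_j=\{n_k:k\in K_j\}$, $I_j=\{j,\dots,N\}$ and $g=g^{B_1}$. Property (2) follows from the first half of \eqref{eq:triangular}. If $i,l\ge j$, property (3) is trivial for $j=1$ and follows from \eqref{eq:blocks} for $j>1$. If $\min(i,l)<j$, it follows from the second half of \eqref{eq:triangular}.
\end{proof}

\subsection{The lower bound}

We next spread a given operator evenly over a partition of the identity.

\begin{lem}\label{lem:flat}
Let $a\in\R$ be positive, and let $0<\sigma<\norm a_2$. There are $N\ge1$ and projections $p_1,\dots,p_N\in\R$ of trace $1/N$, with sum $1$, such that $p_ja^2p_j\ge\sigma^2p_j$ for all $j$.
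\end{lem}

\begin{proof}
Approximate $a^2$ from below by a nonnegative combination $b$ of finitely many orthogonal spectral projections, with $\tau(b)>\sigma^2$. By slightly shrinking these projections, we may assume that their traces are multiples of $1/N$ for some $N$. Then $b$ is a diagonal matrix in a unital copy of $M_N(\mathbb C)$ in $\R$. The rank one projections $p_j$ onto the Fourier basis satisfy $p_jbp_j=\tau(b)p_j$.
\end{proof}

\begin{prop}\label{prop:model}
Let $\delta$ be as in Lemma~\ref{lem:ramsey}, let $a\in\R$ be positive and let $0<\sigma<\norm a_2$. There is a unitary $D\in\M\ot\R$ such that every projection $e\in\M\ot\R$ with $\tau(1-e)\le\delta^2/8$ satisfies
\[
\sup_n\norm{\Delta_n(aD)e}_\infty\ge\frac{\delta\sigma}4 .
\]
\end{prop}

\begin{proof}
Take $p_1,\dots,p_N$ from Lemma~\ref{lem:flat}. Apply Lemma~\ref{lem:ramsey} with $\e$ so small that $\e':=N^2\norm a_\infty^2\e$ satisfies $4N\e'\le\delta^2\sigma^2/4$. Define
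\[
D=\sum_iv_i\otimes p_i,\qquad
\Gamma=\sum_{i,l}g_{il}\otimes p_ia^2p_l,\qquad
Q_j=\sum_{i\in I_j}p_i .
\]
The operator $D$ is unitary, and $\Gamma\ge0$ because $g\ge0$. Since $\Delta_n(aD)=\sum_i\Delta_nv_i\otimes ap_i$, property (3) gives
\begin{equation}\label{eq:gram}
\Big\|\frac1{|B_j|}\sum_{n\in B_j}|\Delta_n(aD)|^2-Q_j\Gamma Q_j\Big\|_1\le\e' .
\end{equation}

Let $e$ be as in the statement, and suppose that $C:=\sup_n\norm{\Delta_n(aD)e}_\infty$ is finite. For every projection $s\le e$ with $\tau(s)\le1/N$, inequality \eqref{eq:gram} yields
\begin{equation}\label{eq:smallrank}
\norm{\Gamma^{1/2}Q_js}_2^2\le\frac{C^2}N+\e',\qquad1\le j\le N .
\end{equation}
Let $s_j$ be the right support of $p_je$. Then $s_j\le e$, $\tau(s_j)\le1/N$ and $p_je=p_js_j$. By property (1), $p_j$ equals $Q_j$ or $Q_j-Q_{j+1}$, where $Q_{N+1}=0$. Applying \eqref{eq:smallrank} with $s=s_j$ and summing over $j$, we obtain
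\[
\tau\Big(e\sum_jp_j\Gamma p_j\Big)=\sum_j\norm{\Gamma^{1/2}p_js_j}_2^2\le4C^2+4N\e' .
\]

On the other hand,
\[
\sum_jp_j\Gamma p_j=\sum_jg_{jj}\otimes p_ja^2p_j\ge\sigma^2H,\qquad\text{where }H:=\sum_jg_{jj}\otimes p_j .
\]
By property (2), $0\le H\le4$ and $\tau(H)\ge\delta^2$. Hence $\tau(eH)\ge\delta^2-4\tau(1-e)\ge\delta^2/2$. Comparing the two estimates gives $4C^2\ge\delta^2\sigma^2/4$, as required.
\end{proof}

\section{Generic divergence}\label{sec:generic}

We now insert these examples into the tail of an element outside $L_2$. Put $\N=\M\ot\R$. The next lemma lets us prescribe a unitary on a small projection while changing it only slightly.

\begin{lem}\label{lem:perturb}
Let $w,D\in\N$ be unitaries and let $q\in\N$ be a projection. There are unitaries $w_+,w_-\in\N$ such that
\[
w_+-w_-=2qD\qquad\text{and}\qquad\norm{w_\pm-w}_2\le5\,\tau(q)^{1/2}.
\]
\end{lem}

\begin{proof}
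The partial isometry $v=qDw^*$ satisfies $vv^*=q$. Put $r=q\vee v^*v$, so that $\tau(r)\le2\tau(q)$. The algebra $r\N r$ is finite, so $v$ extends to a unitary $v'$ of $r\N r$ with $qv'=v$. Set
\[
w_+=(v'+1-r)w,\qquad w_-=(1-2q)w_+ .
\]
Then $qw_+=qD$, which gives the first identity. The estimate follows from $\norm{w_+-w}_2\le2\tau(r)^{1/2}$ and $\norm{w_+-w_-}_2=2\tau(q)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Set $\gamma=\delta^2/32$. For an integer $C\ge1$, let $Z_C$ be the set of unitaries $w\in\N$ for which there is $h\in\N$ with
\[
0\le h\le1,\qquad\tau(1-h)\le\gamma,\qquad\sup_n\norm{\Phi_n(yw)h}_\infty\le C .
\]
By Baire's theorem and \eqref{eq:bounded}, it suffices to show that each $Z_C$ is closed and has empty interior.

\medskip
\noindent\textit{Closedness.} Let $w_i\in Z_C$ converge to $w$, with corresponding operators $h_i$. Approximating $y$ in $L_1$ by bounded elements shows that $yw_i\to yw$ in $L_1$. Let $h$ be a weak* cluster point of $(h_i)$. Then $0\le h\le1$ and $\tau(1-h)\le\gamma$. For $b\in\N$, the number $\tau(b\,\Phi_n(yw)h)$ is a cluster point of the numbers $\tau(b\,\Phi_n(yw_i)h_i)$, so its modulus is at most $C\norm b_1$. By duality, $\norm{\Phi_n(yw)h}_\infty\le C$. Thus $w\in Z_C$.

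\medskip
\noindent\textit{Passage to projections.} Let $w\in Z_C$, with corresponding operator $h$, and put $e=\Ind_{[1/2,1]}(h)$. Then $\tau(1-e)\le2\gamma$ and $\norm{\Phi_n(yw)e}_\infty\le2C$. The same bound holds for the $L_1$-limit $P(yw)e$. Hence
\begin{equation}\label{eq:proj}
\sup_n\norm{\Delta_n(yw)e}_\infty\le4C .
\end{equation}

\medskip
\noindent\textit{Empty interior.} Suppose that $Z_C$ contains the open ball of radius $\rho$ around a unitary $w$. Put $\sigma=17C/\delta$. Since $y\notin L_2$, there are $t<t'<\infty$ such that the projection $q=\Ind_{(t,t']}(y)$ satisfies
\[
5\,\tau(q)^{1/2}<\rho\qquad\text{and}\qquad\norm{yq}_2>\sigma .
\]
Apply Proposition~\ref{prop:model} to $a=yq$ to obtain $D$, and then Lemma~\ref{lem:perturb} to obtain $w_\pm$. Both $w_+$ and $w_-$ belong to $Z_C$. Let $e_\pm$ be projections satisfying \eqref{eq:proj} for them, and put $e=e_+\wedge e_-$. Then $\tau(1-e)\le4\gamma=\delta^2/8$. Since $2aD=yw_+-yw_-$, we have
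\[
\sup_n\norm{\Delta_n(aD)e}_\infty\le4C<\frac{\delta\sigma}4 .
\]
This contradicts Proposition~\ref{prop:model}.
\end{proof}

\section{Convergence on $L_1$}\label{sec:bv}

\subsection{Sequences of bounded variation}

Cuculescu's construction \cite{Cuc71} removes the large part of $ex_ne$ at each step. We remove the large part of $|x_ne|$ instead, and use its trace to account for the removed projections.

\begin{lem}\label{lem:bv}
Let $(x_n)_{n\ge0}$ be a sequence in $L_1(\M)$ with $x_0=0$ and $V:=\sum_{n\ge1}\norm{x_n-x_{n-1}}_1<\infty$. For every $\lambda>0$ there is a projection $e$ such that
\[
\tau(1-e)\le V/\lambda\qquad\text{and}\qquad\sup_n\norm{x_ne}_\infty\le\lambda .
\]
Moreover, $(x_n)$ converges almost uniformly to its $L_1$-limit.
\end{lem}

\begin{proof}
Put $e_0=1$, and define inductively
\[
b_n=|x_ne_{n-1}|,\qquad e_n=e_{n-1}-\Ind_{(\lambda,\infty)}(b_n).
\]
The operator $b_n$ is supported under $e_{n-1}$. So $e_n\le e_{n-1}$ is a projection commuting with $b_n$, and $|x_ne_n|=b_ne_n\le\lambda$. It follows that
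\[
\norm{x_ne_n}_1+\lambda\,\tau(e_{n-1}-e_n)\le\tau(b_n)\le\norm{x_{n-1}e_{n-1}}_1+\norm{x_n-x_{n-1}}_1 .
\]
Summing over $n$ proves the first assertion with $e=\bigwedge_ne_n$.

Let $x$ be the $L_1$-limit. Choose $m_j$ with $\sum_{n>m_j}\norm{x_n-x_{n-1}}_1\le8^{-j}$. Apply the first assertion to $(x_{m_j+n}-x_{m_j})_{n\ge0}$ with $\lambda=2^{-j}$. This gives a projection $f_j$ with $\tau(1-f_j)\le4^{-j}$. The resulting bound passes to the limit $x-x_{m_j}$, so
\[
\norm{(x_n-x)f_j}_\infty\le2^{1-j}\qquad(n\ge m_j).
\]
The projections $\bigwedge_{j\ge J}f_j$ then give almost uniform convergence.
\end{proof}

\subsection{Decomposition by height}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By linearity we may assume that $x\ge0$. Put
\[
q_1=\Ind_{[0,H_2]}(x),\qquad q_k=\Ind_{(H_k,H_{k+1}]}(x)\quad(k\ge2),\qquad x_k=xq_k .
\]
Then $\norm{x_k}_\infty\le H_{k+1}$ and $\sum_k\norm{x_k}_1=\norm x_1$. We split $A_n(x)=y_n+z_n$, where
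\[
y_n=\sum_{k\le n}A_n(x_k),\qquad z_n=\sum_{k>n}A_n(x_k).
\]

\medskip
\noindent\textit{The low part.} We have
\[
y_{n+1}-y_n=A_{n+1}(x_{n+1})+\sum_{k\le n}(A_{n+1}-A_n)(x_k).
\]
With $y_0=0$, condition (ii) gives
\[
\sum_{n\ge0}\norm{y_{n+1}-y_n}_1\le(1+C)\norm x_1+C .
\]
Since $\norm{z_n}_1\to0$ and $A_n(x)\to\Eb x$ in $L_1$, the $L_1$-limit of $(y_n)$ is $\Eb x$. By Lemma~\ref{lem:bv}, $y_n\to\Eb x$ almost uniformly.

\medskip
\noindent\textit{The high part.} For $k\ge2$, let $r_k$ be the supremum of the projections $\alpha_g(q_k)$ over $g\in\supp\nu_1\cup\dots\cup\supp\nu_{k-1}$. By condition (i),
\[
\tau(r_k)\le H_k\,\tau(q_k)\le\norm{x_k}_1 .
\]
The projections $e_K=1-\bigvee_{k>K}r_k$ therefore satisfy $\tau(1-e_K)\to0$ as $K\to\infty$. If $k>n\ge K$, then $A_n(x_k)=A_n(x_k)r_k$, and so $A_n(x_k)e_K=0$. Hence $z_ne_K=0$ for all $n\ge K$. Thus $z_n\to0$ almost uniformly, which completes the proof.
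\end{proof}

\end{document}
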